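\documentclass[12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\aaa}{\mathcal{A}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\ee}{\mathcal{E}}
\newcommand{\ff}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\mm}{\mathcal{M}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{definition}{Definition}

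\title{Octopuses and thin bases:\\ generating all sets with few unions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A family of subsets of $\{1,\ldots,n\}$ is a $k$-base if every subset is a union of at most $k$ of its members. One gets a $k$-base of size roughly $k2^{n/k}$ by splitting the ground set into $k$ almost equal parts and taking the non-empty subsets of each part. Erd\H{o}s asked whether this is optimal for $k=2$. Frein, L\'ev\^eque and Seb\H{o} conjectured that it is optimal for all $n$ and $k$.

We disprove their conjecture for every $k\ge 35$ and all sufficiently large $n$. We show that the smallest $k$-base has $(k/e+\Theta(\log k))2^{n/k}$ members, so the counting lower bound is asymptotically sharp as $k$ grows. The sets missed by a random construction are picked up by octopuses, families with a large body and short tentacles resembling those found by Kupavskii and Noskov in a product problem for small intersections.

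The same construction applies to the postage stamp problem: for large $n$, the smallest additive basis of order $h$ for $\{1,\ldots,n\}$ has $(h/e+\Theta(\log h))n^{1/h}$ elements.
\end{abstract}

\section{Introduction}

A family $\G$ of subsets of an $n$-element set is called a \textit{$k$-base} if every subset is a union of at most $k$ members of $\G$. It is called a \textit{$k$-generator} if these members can always be chosen pairwise disjoint. Such families describe the stock of ready-made modules from which any combination of $n$ options can be assembled in $k$ steps~\cite{FLS}.

There is one obvious example. Write $n=qk+r$ with $0\le r<k$, split the ground set into $k$ parts of sizes $q$ and $q+1$, and take all non-empty subsets of each part. This $k$-generator has
\begin{align}
\label{eq: standard}
    (k+r)2^q-k\ \ge\ k2^{n/k}-k
\end{align}
members. Erd\H{o}s asked whether it is the smallest $2$-base (see F\"uredi and Katona~\cite{FK}). Frein, L\'ev\^eque and Seb\H{o}~\cite{FLS} conjectured that it is the smallest $k$-generator and also the smallest $k$-base for all $n\ge k$, and proved this for $n\le 3k$. For generators, Ellis~\cite{Ellis} proved the lower bound $(1-o(1))k2^{n/k}$, and Ellis and Sudakov obtained the following.

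\begin{theorem}[\cite{ES}]
\label{theorem: ES}
Let $k\ge 2$ and let $n$ be sufficiently large. If $k=2$ or $k$ divides $n$, then every $k$-generator has at least $(k+r)2^q-k$ members.
\end{theorem}

These proofs count cliques in the disjointness graph of the family, so they say nothing about bases. In this paper we show that bases behave differently.

Our terminology comes from the work of Kupavskii and Noskov~\cite{KN} on families in which two sets from different families share at most $m$ elements. They proved that the product of the sizes is maximized by \textit{octopuses}. The ground set splits into bodies, and a typical member of the $i$-th family is an arbitrary subset of the $i$-th body together with a few elements of other bodies, its tentacles. The bodies give the exponential factor and the tentacles give the rest. Some members carry further tentacles, but these members are too rare to affect the asymptotics. Both features have analogues here, though no theorem of~\cite{KN} is needed. Cubes with tentacles already beat~\eqref{eq: standard}. Octopuses with rare bodies, which can afford long tentacles, turn a random family covering almost all sets into a true base.

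\subsection{Notation}

We write $[n]=\{1,\ldots,n\}$ and $2^V$ for the family of all subsets of $V$. For families $\ff_1,\ff_2$ we put $\ff_1\vee\ff_2=\{F_1\cup F_2: F_i\in\ff_i\}$.

It is convenient to treat unions and sums together. Let $(S,+)$ be a finite commutative monoid. We call $\aaa\subset S$ a \textit{$k$-base of $S$} if every element of $S$ is a sum of at most $k$ elements of $\aaa$. For $S=(2^{[n]},\cup)$ this is the notion above.

\begin{definition}
A \emph{block} is either a Boolean cube $(2^V,\cup)$ or a cyclic group $\ZZ_p$ of prime order. A product $S=S_1\times\ldots\times S_k$ of blocks is \emph{balanced} if $\max_b|S_b|\le 2\min_b|S_b|$.
\end{definition}

For example, a partition $[n]=V_1\sqcup\ldots\sqcup V_k$ into almost equal parts presents $2^{[n]}$ as a balanced product of the blocks $2^{V_b}$.

\begin{definition}
A \emph{representation} of $x\in S$ in $\aaa\subset S$ is a $k$-element subset of $\aaa$ with sum $x$. Several representations are \emph{independent} if no two of them share an element of $\aaa$.
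\end{definition}

Throughout, we use the constant
\begin{align*}
    c_k=\left(8k^8\,k!\right)^{1/k}+1 .
\end{align*}

\subsection{Problem statement and results}

\begin{problem}
\label{problem: main}
What is the smallest size $b(n,k)$ of a $k$-base of $2^{[n]}$?
\end{problem}

The following is the part of the conjecture from~\cite{FLS} that concerns bases. It is Conjecture~3 in~\cite{ES}.

\begin{conjecture}[Frein, L\'ev\^eque, Seb\H{o}]
\label{conjecture: FLS}
If $n=qk+r\ge k$ with $0\le r<k$, then $b(n,k)=(k+r)2^q-k$.
\end{conjecture}

A $k$-base of size $N$ satisfies $\sum_{i\le k}\binom Ni\ge 2^n$, and so
\begin{align}
\label{eq: counting}
    b(n,k)\ge(1-o(1))\,(k!)^{1/k}\,2^{n/k}.
\end{align}
To the best of our knowledge, \eqref{eq: standard} and~\eqref{eq: counting} were the best bounds for large $n$. For large $k$ they differ by a factor of about $e$. Our main result closes this gap at the lower end.

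\begin{theorem}
\label{theorem: main}
For every $k\ge 35$ and all sufficiently large $n$, we have $b(n,k)\le c_k2^{n/k}$.
\end{theorem}

\begin{corollary}
\label{corollary: main}
For every $k\ge 35$ and all sufficiently large $n$, Conjecture~\ref{conjecture: FLS} is false, and
\begin{align*}
    b(n,k)=\Big(\frac ke+\Theta(\log k)\Big)2^{n/k}.
\end{align*}
\end{corollary}

\textbf{Remark.} Our method does not reach small $k$. In particular, the original question of Erd\H{o}s, the case $k=2$, remains open.

\medskip

It is natural to ask how much overlap is needed. Let $b_m(n,k)$ be the smallest size of a family such that every subset of $[n]$ is a union of at most $k$ members, any two of which share at most $m$ elements. This is the restriction studied in~\cite{KN}, and $m=0$ gives generators.

\begin{theorem}
\label{theorem: overlap}
\begin{enumerate}[label=(\alph*)]
    \item For all fixed $k\ge 2$ and $m\ge 0$, we have $b_m(n,k)\ge(1-o(1))k2^{n/k}$.
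    \item For every $k\ge 35$ there is $m$ such that $b_m(n,k)\le(k^{1+2/k}+2)2^{n/k}$ for all sufficiently large $n$.
\end{enumerate}
\end{theorem}

The constant in (b) is $k+O(\log k)$. For large $k$ and $r=\lfloor k/2\rfloor$, the left-hand side of~\eqref{eq: standard} exceeds $1.06\,k2^{n/k}$. So Conjecture~\ref{conjecture: FLS} fails already with overlaps bounded independently of $n$, while the factor $e$ requires unbounded overlaps.

\subsection{The postage stamp problem}

The additive analogue of Problem~\ref{problem: main} goes back to Rohrbach~\cite{Rohrbach}.

\begin{problem}
What is the smallest size $F_h(n)$ of a set of positive integers such that every element of $[n]$ is a sum of at most $h$ of them, with repetitions allowed?
\end{problem}

Counting and digit expansions show that $F_h(n)/n^{1/h}$ is asymptotically between $(h!)^{1/h}$ and $h$. The best upper bound for large $h$ that we are aware of is due to Faust and Tait~\cite{FT}, who replaced $h$ by about $\frac{\sqrt3}{2}h$ using a construction of Jia and Shen~\cite{JS}. Here too the counting bound is asymptotically sharp.

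\begin{theorem}
\label{theorem: stamps}
For every $h\ge 36$ and all sufficiently large $n$, we have $F_h(n)\le(c_{h-1}+2)n^{1/h}$. Consequently,
\begin{align*}
    F_h(n)=\Big(\frac he+\Theta(\log h)\Big)n^{1/h}.
\end{align*}
\end{theorem}

\subsection{Organization of the paper}

Section~\ref{section: tools} states the known results that we need. Section~\ref{section: sketch} explains the construction informally. Theorem~\ref{theorem: main} and Corollary~\ref{corollary: main} are proved in Section~\ref{section: proof}, and Theorems~\ref{theorem: overlap} and~\ref{theorem: stamps} in Section~\ref{section: others}.

The constants in $O(\log k)$, $\Theta(\log k)$ and $\Theta(\log h)$ are absolute. All other asymptotic notation refers to the ground set, or the blocks, growing while the remaining parameters are fixed.

\section{Tools}
\label{section: tools}

\subsection{Concentration inequalities}

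Besides the inequalities of Markov and Chebyshev, we need the lower tail bound of Janson~\cite{Janson}; see also~\cite[Theorem 2.14]{JLR}.

\begin{theorem}[Janson's inequality]
\label{theorem: Janson}
Let $\aaa$ be a random subset of a finite set $\Gamma$ that contains each $a\in\Gamma$ independently with probability $p_a$. Let $\T$ be a collection of subsets of $\Gamma$, and let $\xi$ be the number of its members contained in $\aaa$. Put
\begin{align*}
    \Delta=\sum\PP\left[R\cup R'\subset\aaa\right],
\end{align*}
where the sum is over ordered pairs of distinct $R,R'\in\T$ with $R\cap R'\ne\varnothing$. Then, for $0\le t\le\EE\xi$,
\begin{align*}
    \PP\left[\xi\le\EE\xi-t\right]\le\exp\left(-\frac{t^2}{2(\EE\xi+\Delta)}\right).
\end{align*}
\end{theorem}

\subsection{Counting cliques}

The next two facts are used only for Theorem~\ref{theorem: overlap}(a). The first is the supersaturation theorem of Erd\H{o}s and Simonovits~\cite{ErSi}, applied to the hypergraph of cliques. The second combines the graph removal lemma~\cite{EFR} with Zykov's theorem~\cite{Zykov}.

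\begin{theorem}
\label{theorem: cliques}
Fix $k\ge 2$ and $L\ge1$, and let $H$ be a graph on $N\to\infty$ vertices.
\begin{enumerate}[label=(\roman*)]
    \item If $H$ has $\Omega(N^{k+1})$ copies of $K_{k+1}$, then it has $\Omega(N^{(k+1)L})$ copies of the complete $(k+1)$-partite graph with parts of size $L$.
    \item If $H$ has $o(N^{k+1})$ copies of $K_{k+1}$, then it has at most $(N/k)^k+o(N^k)$ copies of $K_k$.
\end{enumerate}
\end{theorem}

\section{Sketch of the proof of Theorem~\ref{theorem: main}}
\label{section: sketch}

The standard example is wasteful because only a $k!/k^k$ fraction of its $k$-tuples take one set from each part. A random family has no such defect. If a random set contains each element with probability $1-2^{-1/k}$, then the union of $k$ independent copies is uniform on the cube. So $(\lambda k!\,2^n)^{1/k}$ random sets give each set $\lambda$ representations on average. However, about an $e^{-\lambda}$ fraction of the sets get none. Covering all sets in this way needs $\lambda$ of order $n$, which loses an unbounded factor when $k$ is fixed.

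Octopuses can repair a small exceptional family, provided that it is visible inside one part of a balanced partition $V_1,\ldots,V_k$. Remove a set $Z_a$ of about $\log_2k$ elements from each $V_a$. The cubes on the sets $V_a\setminus Z_a$ are now cheap. If $\ee_b$ is a very small family of traces on $V_b$, then the octopus
\begin{align*}
    \ee_b\vee\bigvee_{a\ne b}2^{Z_a},
\end{align*}
with body $\ee_b$ and tentacles in all the other parts, is also cheap. Together they generate every set whose trace on $V_b$ lies in $\ee_b$. This is Section~\ref{subsection: octopuses}.

Thus we need a nearly optimal family whose failures are all visible inside single parts. In Section~\ref{subsection: one block} we take a separate random family $\aaa_b$ on each $V_b$, so that almost every trace has nearly $\lambda$ independent representations. The product $\aaa_1\vee\ldots\vee\aaa_k$ is far too large, and it must be thinned. Thinning it at random would bring back the factor $n$, since there are $2^n$ sets to protect. Instead, we give the members of each $\aaa_b$ labels from a set whose size depends only on $k$, and we keep or discard all members of the product with the same label vector together. Whether a set is still covered now depends only on the labels in its representations. The number of cases no longer grows with $n$, and a union bound works (Section~\ref{subsection: matching}).

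Several ingredients have counterparts elsewhere. Patching the leftover of a random covering on one block of coordinates is the method of Cooper, Ellis and Kahng~\cite{CEK} and of Krivelevich, Sudakov and Vu~\cite{KSV} for covering codes. The two-level structure resembles Forney's concatenated codes~\cite{Forney}, and the outer level is akin to a random hitting set for combinatorial rectangles~\cite{LLSZ}. For cubes, Lemma~\ref{lemma: one block} is a form of soft covering for the multiple-access OR channel~\cite{Steinberg}. For groups it is the usual Poisson estimate for random bases~\cite{ET}.

\section{Proof of Theorem~\ref{theorem: main}}
\label{section: proof}

We prove the following statement, which also gives Theorem~\ref{theorem: stamps}.

\begin{proposition}
\label{proposition: general}
Let $k\ge 35$. Every sufficiently large balanced product $S$ of $k$ blocks has a $k$-base of size at most $c_k|S|^{1/k}$.
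\end{proposition}

Fix $k\ge 35$ and put
\begin{align*}
    \delta=(8k)^{-k},\qquad K=\frac{k^{10}}{\delta},\qquad D=k^4-k^3,\qquad d=k^8,\qquad
    \theta=\left(\frac{d}{D^k\,(k!)^{k-1}}\right)^{1/k}.
\end{align*}
We have $\frac{10\ln k}{k}+\ln(8k)<6.7<\frac k4$ for $k=35$, and the right-hand side grows faster than the left. Hence
\begin{align}
\label{eq: parameters}
    \ln K\le\frac{k^2}{4},\qquad\text{and in particular}\qquad 2e^{-k^2/2}\le\frac\delta2 .
\end{align}

\subsection{Absorbing octopuses}
\label{subsection: octopuses}

\begin{lemma}
\label{lemma: octopuses}
Let $S=S_1\times\ldots\times S_k$ be a sufficiently large balanced product of blocks, and let $\ee_b\subset S_b$ satisfy $|\ee_b|\le\delta|S_b|$ for each $b\in[k]$. Then there is $\oo\subset S$ with $|\oo|\le|S|^{1/k}$ such that every $x\in S$ with $x_b\in\ee_b$ for some $b$ is a sum of $k$ elements of $\oo$. If $S$ is a Boolean cube, the summands can be chosen pairwise disjoint.
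\end{lemma}

\begin{proof}
Let $T$ be the power of two with $4k<T\le 8k$. Each block can be written as a sumset $S_a=\mathcal B_a+\mathcal Z_a$ with
\begin{align*}
    |\mathcal Z_a|=T,\qquad|\mathcal B_a|\le\frac{|S_a|}{T}+1 .
\end{align*}
If $S_a=2^{V_a}$, take $\mathcal Z_a=2^{Z_a}$ and $\mathcal B_a=2^{V_a\setminus Z_a}$, where $Z_a\subset V_a$ has $\log_2T$ elements. If $S_a=\ZZ_p$, take $\mathcal Z_a=\{0,\ldots,T-1\}$ and let $\mathcal B_a$ consist of the multiples of $T$ in $\{0,\ldots,p-1\}$.

We regard $S_a$ as a subset of $S$ by putting neutral elements in the other coordinates, and define
\begin{align*}
    \oo=\bigcup_{a\in[k]}\mathcal B_a\ \cup\ \bigcup_{b\in[k]}\left\{y\in S: y_b\in\ee_b\text{ and }y_a\in\mathcal Z_a\text{ for all }a\ne b\right\}.
\end{align*}
Suppose that $x_b\in\ee_b$. For $a\ne b$ write $x_a=u_a+y_a$ with $u_a\in\mathcal B_a$ and $y_a\in\mathcal Z_a$, and put $y_b=x_b$. Then $x=y+\sum_{a\ne b}u_a$ is a sum of $k$ elements of $\oo$. In a cube these $k$ sets are pairwise disjoint.

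Since $\delta\le T^{-k}$ and $|S_b|\le 2|S|^{1/k}$, we get
\begin{align*}
    |\oo|\le\sum_{b\in[k]}\left(\frac{|S_b|}{T}+1+\delta T^{k-1}|S_b|\right)\le\frac{4k}{T}|S|^{1/k}+k .
\end{align*}
As $4k<T$, this is at most $|S|^{1/k}$ when $S$ is large.
\end{proof}

\subsection{Almost bases in one block}
\label{subsection: one block}

\begin{lemma}
\label{lemma: one block}
Fix $\lambda>0$ and $0<\eps<1$, and let $S$ be a sufficiently large block. Then there is $\aaa\subset S$ with
\begin{align*}
    |\aaa|\le(1+o(1))\left(\lambda\,k!\,|S|\right)^{1/k}
\end{align*}
such that all but at most $2e^{-\eps^2\lambda/2}|S|$ elements of $S$ have at least $(1-\eps)\lambda$ independent representations in $\aaa$.
\end{lemma}

Put $M=(\lambda k!|S|)^{1/k}$. We first choose the probabilities. Given numbers $p_a$, $a\in S$, we write $p(R)=\prod_{a\in R}p_a$.

\begin{claim}
\label{claim: probabilities}
There are $p_a\in[0,1]$, $a\in S$, with $\sum_ap_a\le M$ and the following property. For all but $o(|S|)$ elements $x\in S$ there is a collection $\T_x$ of representations of $x$ in $S$ such that, uniformly in $x$ and $J$,
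\begin{enumerate}[label=(\roman*)]
    \item $\sum_{R\in\T_x}p(R)=\lambda+o(1)$;
    \item $\sum_{R\in\T_x,\,R\supset J}p(R\setminus J)=o(1)$ for every $J\subset S$ with $1\le|J|\le k-1$.
\end{enumerate}
\end{claim}

\begin{proof}
First let $S=\ZZ_p$ with $p>k$. Put $p_a=M/p$, and let $\T_x$ consist of all representations of $x$. Translating a $k$-set by $1$ adds $k$ to its sum, so $|\T_x|=\binom pk/p$ for every $x$. This gives (i). A set $J$ of size $j$ lies in at most $p^{k-j-1}$ members of $\T_x$. So the sum in (ii) is at most $M^{k-j}/p=O(p^{-1/k})$.

Now let $S=2^V$ with $|V|=v$. Put $\rho=1-2^{-1/k}$, and let $\mu$ be the distribution of a random subset of $V$ that contains each element independently with probability $\rho$. The union of $j$ independent samples from $\mu$ contains each element independently with probability $1-2^{-j/k}$. In particular, the union of $k$ samples is uniform on $2^V$. Define
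\begin{align*}
    p_A=M\mu(A)=(\lambda k!)^{1/k}\left(\frac{\rho}{1-\rho}\right)^{|A|}\qquad\text{if }\big||A|-\rho v\big|\le v^{2/3},
\end{align*}
and $p_A=0$ otherwise. Then $\sum_Ap_A\le M$, and $p_A=o(1)$ because $\rho<1/2$.

Call a tuple $(A_1,\ldots,A_k)$ \textit{typical} if, for every non-empty $I\subset[k]$,
\begin{align*}
    \left|\,\Big|\bigcup_{i\in I}A_i\Big|-\big(1-2^{-|I|/k}\big)v\,\right|\le v^{2/3}.
\end{align*}
This property does not depend on the order. For large $v$ the sets in a typical tuple are distinct, since $|A_i\cup A_j|>|A_i|$ for $i\ne j$. Let $\T_X$ consist of the typical $k$-element families with union $X$.

By Chebyshev's inequality, $k$ independent samples from $\mu$ fail to be typical with some probability $\eta=o(1)$. Let $q_X$ be the conditional probability that they are typical, given that their union is $X$. The average of $1-q_X$ over all $X\subset V$ equals $\eta$. Hence $q_X\ge1-\sqrt\eta$ for all but at most $\sqrt\eta\,2^v$ sets $X$. Property (i) follows for the remaining $X$, because
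\begin{align*}
    \sum_{R\in\T_X}p(R)=\frac{M^k}{k!}\cdot2^{-v}q_X=\lambda q_X .
\end{align*}

For (ii), we may assume that $J$ is contained in a member of $\T_X$. Let $j=|J|$, let $U$ be the union of the sets in $J$, and put $y=2^{1-j/k}\in(1,2)$. Then $U\subset X$ and, by typicality,
\begin{align*}
    |X|=\frac v2+O(v^{2/3}),\qquad|X\setminus U|=(y-1)\frac v2+O(v^{2/3}).
\end{align*}
Let $W$ be the union of $k-j$ independent samples from $\mu$. It contains each element independently with probability $1-1/y$. Since $M^{k-j}=O(y^v)$, the sum in (ii) is at most
\begin{align*}
    M^{k-j}\,\PP\left[X\setminus U\subset W\subset X\right]
    &=M^{k-j}\Big(1-\frac1y\Big)^{|X\setminus U|}y^{-(v-|X|)}\\
    &\le\Big(y^{2-y}(y-1)^{y-1}\Big)^{v/2}e^{O(v^{2/3})}.
\end{align*}
The AM--GM inequality with weights $2-y$ and $y-1$ gives
\begin{align*}
    y^{2-y}(y-1)^{y-1}<(2-y)y+(y-1)^2=1 .
\end{align*}
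There are only $k-1$ possible values of $y$, so the sum is $e^{-\Omega(v)}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma: one block}]
Include each $a\in S$ in $\aaa$ independently with the probability $p_a$ from Claim~\ref{claim: probabilities}. Take $x$ for which (i) and (ii) hold, and apply Theorem~\ref{theorem: Janson} to $\T_x$. We have $\EE\xi=\lambda+o(1)$ and
\begin{align*}
    \Delta\le\sum_{R\in\T_x}p(R)\sum_{\varnothing\ne J\subsetneq R}\ \sum_{R'\in\T_x,\,R'\supset J}p(R'\setminus J)=o(1).
\end{align*}
Therefore $\PP[\xi\le(1-\eps)\lambda]\le e^{-\eps^2\lambda/2}+o(1)$. Moreover, the probability that $\aaa$ contains two distinct intersecting members of $\T_x$ is at most $\Delta=o(1)$.

So the expected number of elements with fewer than $(1-\eps)\lambda$ independent representations is at most $(e^{-\eps^2\lambda/2}+o(1))|S|$. By Markov's inequality, their number is at most $2e^{-\eps^2\lambda/2}|S|$ with probability at least $1/2-o(1)$. The mean and the variance of $|\aaa|$ are at most $M$, so $|\aaa|\le M+M^{2/3}$ with probability $1-o(1)$. Hence some outcome has both properties.
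\end{proof}

\subsection{Matching the blocks}
\label{subsection: matching}

Nothing in this subsection depends on $S$.

\begin{definition}
A \emph{pattern} is a collection of $D$ pairwise disjoint $k$-element subsets of $[K]$. A \emph{matching} for patterns $P_1,\ldots,P_k$ is a set of $k$ vectors $w^1,\ldots,w^k\in[K]^k$ such that $\{w^1_b,\ldots,w^k_b\}\in P_b$ for every $b\in[k]$.
\end{definition}

\begin{lemma}
\label{lemma: matching}
Let $\cc$ be a random subset of $[K]^k$ that contains each vector independently with probability $\theta$. With probability at least $1-e^{-k^7/4}$, the set $\cc$ contains a matching for every $k$-tuple of patterns.
\end{lemma}

\begin{proof}
Fix $P_1,\ldots,P_k$ and apply Theorem~\ref{theorem: Janson} to the collection of their matchings. To specify a matching, we choose a member of each pattern and then a bijection from the first chosen member to each of the others. So there are $D^k(k!)^{k-1}$ matchings, and $\EE\xi=d$ by the choice of $\theta$.

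The members of a pattern are pairwise disjoint. Hence two matchings that share a vector use the same member of every $P_b$. It follows that, for $1\le s\le k-1$, any $k-s$ vectors of a matching lie in exactly $(s!)^{k-1}$ matchings. Since $s!\le(k!)^{s/k}$, we have $(s!)^{k-1}\theta^s\le(d^{1/k}/D)^s$. Also $kd^{1/k}\le k^2\le D/2$. Thus
\begin{align*}
    \Delta\le d\sum_{s=1}^{k-1}\binom ks(s!)^{k-1}\theta^s\le d\sum_{s\ge1}\left(\frac{kd^{1/k}}{D}\right)^s\le d .
\end{align*}
Theorem~\ref{theorem: Janson} with $t=d$ gives $\PP[\xi=0]\le e^{-d/4}$.

There are at most $K^{kD}$ patterns. By~\eqref{eq: parameters}, the probability that some $k$-tuple of patterns has no matching in $\cc$ is at most
\begin{align*}
    K^{k^2D}e^{-d/4}\le\exp\left(\frac{k^8-k^7}{4}-\frac{k^8}{4}\right)=e^{-k^7/4}.&\qedhere
\end{align*}
\end{proof}

\subsection{Proof}

\begin{proof}[Proof of Proposition~\ref{proposition: general}]
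Let $S=S_1\times\ldots\times S_k$. Apply Lemma~\ref{lemma: one block} to each $S_b$ with $\lambda=k^4$ and $\eps=1/k$, so that $(1-\eps)\lambda=D$ and $\eps^2\lambda/2=k^2/2$. We obtain sets $\aaa_b\subset S_b$ with
\begin{align}
\label{eq: product}
    \prod_{b\in[k]}|\aaa_b|\le(1+o(1))\,k^4\,k!\,|S|^{1/k}.
\end{align}
By~\eqref{eq: parameters}, all but at most $\delta|S_b|/2$ elements $y\in S_b$ have $D$ independent representations in $\aaa_b$. For each such $y$, fix $D$ of them. Together they involve $kD$ distinct elements of $\aaa_b$.

Give the elements of $\aaa_b$ independent uniform labels from $[K]$. For a given $y$, two of its $kD$ elements receive the same label with probability at most $\binom{kD}{2}/K\le\delta/2$. So we can fix a labelling $\chi_b\colon\aaa_b\to[K]$ under which this happens for at most $\delta|S_b|/2$ elements $y$. Let $\ee_b$ consist of these elements and of those without $D$ independent representations. Then $|\ee_b|\le\delta|S_b|$. For $y\in S_b\setminus\ee_b$, the label sets of the $D$ fixed representations form a pattern, which we denote by $P_b(y)$.

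Take $\cc$ as in Lemma~\ref{lemma: matching}, and define
\begin{align*}
    \mm=\left\{(a_1,\ldots,a_k)\in\aaa_1\times\ldots\times\aaa_k:\ (\chi_1(a_1),\ldots,\chi_k(a_k))\in\cc\right\}.
\end{align*}
We have $\EE|\mm|=\theta\prod_b|\aaa_b|$. By Markov's inequality, $|\mm|\le(1+1/k)\EE|\mm|$ with probability at least $1/(k+1)$, which exceeds $e^{-k^7/4}$. So we can fix $\cc$ that satisfies this bound and contains a matching for every $k$-tuple of patterns. By~\eqref{eq: product} and the definition of $\theta$,
\begin{align*}
    |\mm|\le(1+o(1))\,\frac{k+1}{k}\cdot\frac{k^4}{D}\cdot\left(d\,k!\,|S|\right)^{1/k}
    =(1+o(1))\,\frac{k+1}{k-1}\left(k^8\,k!\,|S|\right)^{1/k}.
\end{align*}
Since $\big(\frac{k+1}{k-1}\big)^k\le e^{2k/(k-1)}\le e^{70/34}<8$, we get $|\mm|\le(8k^8k!|S|)^{1/k}$ for large $S$.

Let $\oo$ be the set given by Lemma~\ref{lemma: octopuses} for $\ee_1,\ldots,\ee_k$. Then $|\mm\cup\oo|\le c_k|S|^{1/k}$, and it remains to check that $\mm\cup\oo$ is a $k$-base. Take $x\in S$. If $x_b\in\ee_b$ for some $b$, then $x$ is a sum of $k$ elements of $\oo$.

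Otherwise, $\cc$ contains a matching $w^1,\ldots,w^k$ for $P_1(x_1),\ldots,P_k(x_k)$. For each $b$, the set $\{w^1_b,\ldots,w^k_b\}$ is the label set of a representation of $x_b$ in $\aaa_b$. Order this representation as $a^1_b,\ldots,a^k_b$ so that $\chi_b(a^i_b)=w^i_b$. Then $a^i=(a^i_1,\ldots,a^i_k)$ has label vector $w^i\in\cc$, so it belongs to $\mm$. Finally, $a^1+\ldots+a^k=x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: main} and Corollary~\ref{corollary: main}]
The theorem is Proposition~\ref{proposition: general} for $2^{[n]}=2^{V_1}\times\ldots\times2^{V_k}$, where $V_1,\ldots,V_k$ is a partition of $[n]$ into almost equal parts.

By~\eqref{eq: standard}, Conjecture~\ref{conjecture: FLS} fails for all large $n$ as soon as $c_k<k$, that is,
\begin{align*}
    8k^8\,k!<(k-1)^k .
\end{align*}
For $k=35$, the natural logarithm of the left-hand side is less than $122.7$, and that of the right-hand side is greater than $123.4$. When $k$ increases by one, the left-hand side is multiplied by $k(1+1/k)^9<2k$ and the right-hand side by $k\big(\frac{k}{k-1}\big)^k>2k$. So the inequality holds for all $k\ge35$.

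Stirling's formula gives
\begin{align}
\label{eq: Stirling}
    (k!)^{1/k}\ge\frac ke+\frac{\ln(2\pi k)}{2e},\qquad c_k=\frac ke+O(\log k).
\end{align}
Together with~\eqref{eq: counting}, this proves the formula for $b(n,k)$.
\end{proof}

\section{Proofs of Theorems~\ref{theorem: overlap} and~\ref{theorem: stamps}}
\label{section: others}

\subsection{Bounded overlaps}

Part (a) follows the argument of Alon and Frankl~\cite{AF}, as applied to generators by Ellis~\cite{Ellis}. In part (b), the main families are octopuses whose bodies are full cubes and whose tentacles lie in a common bounded set.

\begin{proof}[Proof of Theorem~\ref{theorem: overlap}]
(a) Let $\G$ be a family attaining $b_m(n,k)$, and put $N=|\G|$. By~\eqref{eq: counting}, $N\ge2^{n/k}$ for large $n$. Let $H$ be the graph on $\G$ in which two sets are adjacent if they share at most $m$ elements. Only $O(N^{k-1})$ sets are unions of fewer than $k$ members, so $H$ has at least $2^n-O(N^{k-1})$ copies of $K_k$.

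Put $L=k(k+1)+1$, and consider a complete $(k+1)$-partite subgraph of $H$ with parts of size $L$. The unions of the sets in two different parts share at most $L^2m$ elements. Hence one of these $k+1$ unions has size at most $u=n/(k+1)+O(1)$. The number of $L$-tuples of sets whose union has size at most $u$ is at most $2^{n+Lu}$. This is $o(N^L)$, because $L/k>1+L/(k+1)$. So $H$ has $o(N^{(k+1)L})$ such subgraphs.

By Theorem~\ref{theorem: cliques}(i), $H$ has $o(N^{k+1})$ copies of $K_{k+1}$. Theorem~\ref{theorem: cliques}(ii) now gives $2^n\le(N/k)^k+o(N^k)$, as required.

\medskip

(b) Apply Lemma~\ref{lemma: one block} to a cube $2^Z$ with $\lambda=k^{k+2}/k!$ and $\eps=1/2$. Note that $\eps^2\lambda/2\ge k^2/2$. By~\eqref{eq: parameters}, there is $z_0=z_0(k)$ with the following property. Whenever $|Z|\ge z_0$, there is $\aaa\subset2^Z$ with
\begin{align*}
    |\aaa|\le(k^{1+2/k}+1)2^{|Z|/k}
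\end{align*}
in which all but a $\delta/2$ fraction of the subsets of $Z$ have at least $\lambda/2$ independent representations.

Colour the members of $\aaa$ independently and uniformly with $k$ colours. A representation uses all $k$ colours with probability $k!/k^k$. So a set with at least $\lambda/2$ independent representations has no such rainbow representation with probability at most
\begin{align*}
    \left(1-\frac{k!}{k^k}\right)^{\lambda/2}\le e^{-k^2/2}\le\frac\delta2 .
\end{align*}
Fix a colouring $\aaa=\aaa^{(1)}\sqcup\ldots\sqcup\aaa^{(k)}$ under which all but a $\delta$ fraction of the subsets of $Z$ have a rainbow representation.

Put $m=z_0+k$. For large $n$, choose $Z\subset[n]$ with $z_0\le|Z|\le m$ and $|Z|\equiv n\pmod k$. Split $[n]\setminus Z$ into equal parts $C_1,\ldots,C_k$, and define
\begin{align*}
    \ff_j=2^{C_j}\vee\aaa^{(j)},\qquad j\in[k].
\end{align*}
Sets from different $\ff_j$ meet only inside $Z$, so they share at most $m$ elements. Also
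\begin{align*}
    \sum_j|\ff_j|=2^{(n-|Z|)/k}|\aaa|\le(k^{1+2/k}+1)2^{n/k}.
\end{align*}
If $X\cap Z$ has a rainbow representation, then $X\in\ff_1\vee\ldots\vee\ff_k$.

For the remaining sets $X$, take a partition of $[n]$ into almost equal parts $V_1,\ldots,V_k$ with $Z\subset V_1$. Let $\ee_1$ consist of those $Y\subset V_1$ for which $Y\cap Z$ has no rainbow representation, and let $\ee_b=\varnothing$ for $b\ge2$. By Lemma~\ref{lemma: octopuses}, all remaining sets are disjoint unions of $k$ members of a family of size at most $2^{n/k}$. Adding this family to $\ff_1\cup\ldots\cup\ff_k$ completes the proof.
\end{proof}

\subsection{Intervals}

We pass from a cyclic group to an interval in the standard way, spending one summand on multiples of the modulus; compare~\cite{FT}.

\begin{proof}[Proof of Theorem~\ref{theorem: stamps}]
Put $k=h-1$ and $P=n^{1/h}$. By the prime number theorem, there are distinct primes $p_1,\ldots,p_k$ with $P\le p_b\le(1+o(1))P$. Let $N=p_1\cdots p_k$. Then $\ZZ_N\cong\ZZ_{p_1}\times\ldots\times\ZZ_{p_k}$ is a balanced product of blocks. By Proposition~\ref{proposition: general}, it has a $k$-base $A\subset\{0,\ldots,N-1\}$ with $|A|\le(c_k+o(1))P$.

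Let $B$ be the set of multiples of $N$ in $[n]$. Then $|B|\le n/N\le P$. Every integer $x$ with $kN\le x\le n$ is congruent modulo $N$ to a sum $s$ of at most $k$ elements of $A$. Since $0\le s<kN$, we have $x-s\in B$. So $x$ is a sum of at most $h$ elements of $A\cup B$.

To cover the integers below $kN$, put $g=\lceil(kN)^{1/h}\rceil$ and $C=\{ig^j:1\le i<g,\ 0\le j<h\}$. Every positive integer below $kN$ is a sum of at most $h$ elements of $C$, by its expansion in base $g$. Moreover, $|C|\le hg=O(P^{k/h})=o(P)$. Hence
\begin{align*}
    F_h(n)\le|A|+|B|+|C|\le(c_{h-1}+1+o(1))n^{1/h}.
\end{align*}

Conversely, $\binom{F_h(n)+h}{h}\ge n$ gives $F_h(n)\ge(1-o(1))(h!\,n)^{1/h}$. The asymptotic formula now follows from~\eqref{eq: Stirling}.
\end{proof}

\section{Conclusion}

For large $k$ and $n$, the smallest $k$-base has about $(k/e)2^{n/k}$ members, whereas bounded overlaps force about $k2^{n/k}$. In our base, the average number of representations of a set is at most an absolute constant times $k^8$. In the standard example, the ratio $\binom{|\G|}{k}/2^n$ is exponential in $k$.

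We have not optimized the exponent $8$ or the threshold $35$. We do not know whether the average number of representations can be bounded independently of $k$, and we have not determined the constant in front of $2^{n/k}$ for any single $k\ge2$. The random step needs many representations per set, while for $k=2$ a counterexample can have only about two on average. So the question of Erd\H{o}s seems to need a different idea.

\end{document}
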